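\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfG}{\mathsf G}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfn}{\mathsf n}
\newcommand{\bK}{\mathbf K}
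\newcommand{\dd}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\Ups}{\Upsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\CIc}{C^\infty_{\mathrm c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title{Constraint damping on dynamical spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic formulations of Einstein's equations have solutions that violate the constraints, and damping terms are added in order to make the violations decay. Proofs that this works have been tied to particular, highly symmetric spacetimes. We treat general spacetimes. First, we show that Killing fields on future light cones are the only obstruction: in their absence, a lower order term reduces all violations in a bounded region by any given factor within a fixed time. Second, for spacetimes containing black holes, we construct damping terms such that exponentially localized violations decay at any prescribed exponential rate along every bounded solution of the fully nonlinear equation. This requires neither stationarity, nor closeness to a known solution, nor smallness of the violation. Third, once the excised region has stopped moving, every such global solution converges exponentially to an exact solution of Einstein's equations. This is the behavior conjectured for damped formulations by Brodbeck, Frittelli, H\"ubner, and Reula.
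\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{SI}

We determine when violations of the Einstein constraint equations can be damped by lower order terms. Let $g$ be a metric of signature $(-,+,\ldots,+)$ on a manifold $M$ of dimension $n+1\geq 3$. In the notation of Hintz \cite{HintzCD}, let $\delta_g^*$ be the symmetric gradient on 1-forms, $\delta_g$ its formal adjoint, and $\sfG_g=\mathrm{Id}-\frac12 g\tr_g$. Given a bundle map $\cC\colon T^*M\to S^2T^*M$, put
\[
  \delta_{g,\cC}^*:=\delta_g^*+\cC,\qquad \Box_g^\cC:=2\delta_g\sfG_g\delta_{g,\cC}^*.
\]
The \emph{damped Einstein equation}, with cosmological constant $\Lambda\in\R$, is
\begin{equation}
\label{EqIEin}
  \Ric(g)-\Lambda g-\delta_{g,\cC}^*\Ups=0.
\end{equation}
The 1-form $\Ups$ may be an additional unknown, as in the Z4 system \cite{Z4}. It may also be the gauge 1-form $\Ups_{g^0}(g)=(\tr_g(\nabla^g-\nabla^{g^0}))^\flat$ of a background metric $g^0$, plus a gauge source; then \eqref{EqIEin} is a quasilinear wave equation for $g$. In both cases, the Bianchi identity gives
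\begin{equation}
\label{EqISub}
  \Box_g^\cC\Ups=0.
\end{equation}
The Cauchy data for which $\Ups$ and its time derivative vanish form the \emph{constraint surface}. They evolve into Einstein metrics. The problem is to choose $\cC$ so that this surface attracts the other solutions.

There is one evident obstruction. By \eqref{EqISub}, the tensor $\sfG_g\delta_{g,\cC}^*\Ups$ is divergence-free. A Killing field therefore gives a conserved charge, whatever $\cC$ is, and a violation carrying this charge can only disappear from a region by leaving it. Our first result says that nothing else stands in the way.

We call an open set $\Omega$ a \emph{past set} if $J^-(\Omega)\subset\Omega$. Given a time function $t$, we write $\Sigma_t$ for its level sets, $\Omega_t=\Omega\cap\Sigma_t$, and $\omega[t]$ for the Cauchy data of $\omega$ at $\Sigma_t$. These are measured in $\cH^s=H^s\oplus H^{s-1}$; see \S\ref{SD}.

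\begin{thm}[Killing fields are the only obstruction]
\label{ThmIKill}
Let $(M,g)$ be globally hyperbolic, and let $t\colon M\to\R$ be a smooth time function with timelike differential, all of whose level sets are Cauchy hypersurfaces. Let $\Omega\subset M$ be a past set with precompact slices $\Omega_t$. The following are equivalent.
\begin{enumerate}
\item\label{ItINoKill} No set $I^+(p)$ that is contained in $\Omega$ carries a nontrivial Killing field.
\item\label{ItIDamp} For every $t_0$ there exists $t_1>t_0$ with the following property. For all $\eps>0$ and $N\in\N$ there is a smooth bundle map $\cC$, with compact support in $\{t_0<t<t_1\}$, such that all solutions of $\Box_g^\cC\omega=0$ in $\Omega$ satisfy
\[
  \|\omega[t_1]\|_{\cH^s(\Omega_{t_1})}\leq\eps\,\|\omega[t_0]\|_{\cH^s(\Omega_{t_0})},\qquad |s|\leq N.
\]
\end{enumerate}
\end{thm}

Theorem~\ref{ThmK} specifies which times $t_1$ work. If $g$ has no local Killing fields, which is the generic situation (cf.\ \cite{BCS}), then \emph{every} $t_1>t_0$ does. One may take $\Omega=M$ when the slices are closed, although violations then have nowhere to go.

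The map $\cC$ in Theorem~\ref{ThmIKill} is adapted to $g$. In the nonlinear problem, $g$ is the unknown, and $\cC$ has to be chosen first. We show that this can be done when there are black holes to absorb the violations. All that must be known in advance is a bound on the metric and a way of falling into one of the black holes.

\begin{definition}[Black hole configurations]
\label{DefIConf}
Let $M=[0,\infty)_t\times\R^n_x$. A \emph{black hole configuration} $(\hat g,\Omega,w)$ consists of a Lorentzian metric $\hat g$, a relatively open set $\Omega\subset M$, and a Lipschitz function $w\colon M\to[0,\infty)$. We require that $\hat g$ and $\hat g^{-1}$ be bounded with all derivatives, and that $\dd t$ be uniformly timelike. We further require, for some $C_w>0$, that each $p\in\Omega$ be the initial point of a future inextendible $\hat g$-causal curve along which
\begin{equation}
\label{EqIInfall}
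  w\leq w(p)+C_w-C_w^{-1}(t-t(p))\quad\text{until the curve leaves $\Omega$.}
\end{equation}
A smooth Lorentzian metric $g$ on $[0,T_*)\times\R^n$, $T_*\leq\infty$, is \emph{$(k,B)$-admissible} if
\begin{enumerate}
\item\label{ItIBound} $\|g\|_{C^k}\leq B$, $|g^{-1}|\leq B$, and $g^{-1}(\dd t,\dd t)\leq -B^{-1}$;
\item $g(X,X)\leq -B^{-1}$ for all $\hat g$-causal vectors $X$ with $\dd t(X)=1$;
\item $\Omega\cap\{t<T_*\}$ is a past set for $g$.
\end{enumerate}
\end{definition}

One should think of $\Omega$ as spacetime with the black hole interiors excised, and of $w$ as the distance to the nearest black hole. No equation is imposed on $g$ outside $\Omega$. The metric $\hat g$ only serves as a lower bound for the light cones; it need not be close to $g$.

For example, let $g$ be a subextremal Kerr metric in ingoing Kerr--Schild form, with the Kerr--Schild term cut off smoothly inside $\{r<r_0\}$, $r_-<r_0<r_+$. One can then take $\Omega=\{r>r_0\}$, $w=|x|$, and $\hat g=g+\delta\,\dd t^2$ with $\delta>0$ small. For a neighborhood of the domain of outer communications of Kerr--de~Sitter, one takes $w=0$. The definition allows for any number of black holes, which may move and merge.

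Fix a partition of unity $\chi_j=\chi_0(\cdot-j)$, $j\in\Z^n$, with $\chi_0\in\CIc(\{|x|<n\})$, and set
\[
  \|\omega[t]\|_{s,\kappa}^2:=\sum_{j\in\Z^n}e^{2\kappa w(t,j)}\|\chi_j\omega[t]\|_{\cH^s(\Omega_t)}^2.
\]

\begin{thm}[Nonlinear constraint damping]
\label{ThmINl}
For each $N\in\N$ there exists $k=k(n,N)\geq N+2$ such that the following holds. Fix a black hole configuration, $B>0$, and $\alpha>0$. Then there exist $\kappa,C>0$ and a smooth damping term $\cC=\cC(t,x,g(t,x))$, bounded with all $(t,x)$-derivatives, with the following property. If $g$ is $(k,B)$-admissible and $(g,\Ups)$ is a smooth solution of \eqref{EqIEin} in $\Omega\cap\{t<T_*\}$, then
\begin{equation}
\label{EqINl}
  \|\Ups[t]\|_{s,\kappa}\leq Ce^{-\alpha(t-t')}\|\Ups[t']\|_{s,\kappa},\qquad 0\leq t'\leq t<T_*,\quad |s|\leq N.
\end{equation}
\end{thm}

By \eqref{EqIEin}, the tensor $\Ric(g)-\Lambda g$ decays at the same rate, and so do the Hamiltonian and momentum constraints. Since $\cC$ involves no derivatives of $g$, it does not affect the principal part of \eqref{EqIEin}. The proof only uses \eqref{EqISub}. Thus \eqref{EqINl} also holds for the linear equation $\Box_g^\cC\omega=0$ on every admissible metric, and Duhamel's formula extends it to equations with a source.

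The freedom to choose $\alpha$ large has a further consequence.

\begin{thm}[Convergence to an exact solution]
\label{ThmIExact}
Let $N>\frac n2+4$ in Theorem~\ref{ThmINl}. Suppose that for $t\geq t_*$, the slice $\Omega_t=\Omega_\infty$ is a fixed domain with smooth compact boundary. There exists $\alpha_0$, depending only on $n,N,B,\Omega_\infty$, such that the following holds when $\alpha\geq\alpha_0$. For each solution as in Theorem~\ref{ThmINl} with $T_*=\infty$ and $\eps_0:=\|\Ups[0]\|_{N,\kappa}<\infty$, there exist $t_1\geq t_*$ and a Lorentzian metric $g'$ on $\Omega\cap\{t\geq t_1\}$ with
\[
  \Ric(g')=\Lambda g',\qquad \|(g'-g)[t]\|_{\cH^{N-1}(\Omega_t)}\leq C'\eps_0e^{-\alpha t}.
\]
The constant $C'$ is independent of the solution, and $t_1=t_*$ when $\eps_0$ is small.
\end{thm}

\subsection{Context and motivation}

\subsubsection{The constraint surface as an attractor}

Detweiler \cite{Det} observed that free evolution can drive approximate solutions of the constraints away from exact ones. Brodbeck--Frittelli--H\"ubner--Reula \cite{BFHR} proposed to embed Einstein's equations into larger hyperbolic systems with damping, called $\lambda$-systems. They conjectured that solutions with small initial violations approach solutions of Einstein's equations, and they proved that the constraint surface is attracting for the linearization at Minkowski space. Numerical attempts to achieve this for all solutions of a nonlinear $\lambda$-system did not succeed \cite{SH}, and Friedrich \cite{Fri} pointed out that the nonlinearity hidden in \eqref{EqISub} can be dangerous.

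Gundlach--Mart\'in-Garc\'ia--Calabrese--Hinder \cite{GMCH} recognized \eqref{EqIEin} as a particularly simple $\lambda$-system. They proved that their choice of $\cC$ damps the non-constant modes on Minkowski space, and high frequencies on other backgrounds. Their analysis leaves open the cases of large violations and of wavelengths beyond the curvature scale; see \cite{WBH} for numerical experiments. Damping terms of this type are a basic ingredient in simulations of binary black holes \cite{Pre,LSKOR}.

Theorems~\ref{ThmINl} and \ref{ThmIExact} cover all wavelengths and amplitudes. They establish the behavior conjectured in \cite{BFHR} for bounded solutions of the $\lambda$-system \eqref{EqIEin}, with variable damping coefficients, on black hole spacetimes.

\subsubsection{Constraint damping in stability problems}

Damping at all frequencies was proved by Hintz--Vasy \cite{HV} on slowly rotating Kerr--de~Sitter spacetimes, by Hintz--Petersen--Vasy \cite{HPV} in the full subextremal range, and by Hintz \cite{HintzCD} on subextremal Kerr spacetimes. The last result, which is our starting point, enters the proof of the nonlinear stability of Kerr \cite{HintzKerr}. See also \cite{HHV} for a perturbative construction and \cite{Rin} for expanding spacetimes. All of these works concern metrics at or near a specific model. The arguments in \cite{HV,HPV,HintzCD} moreover rest on subprincipal symbol computations for the model metric. No such computation is available for an unknown dynamical metric.

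\begin{rmk}[Scope]
Theorems~\ref{ThmINl} and \ref{ThmIExact} assume a bound on $g$. They do not assert global existence, which may fail on the constraint surface itself. Our damping terms are large and time-dependent, and we make no claim about those used in existing codes. They also do not decay as $|x|\to\infty$. Our results therefore do not contain the theorem of \cite{HintzCD}, whose stationary $\cO(r^{-1})$ damping term is what \cite{HintzKerr} requires.
\end{rmk}

\begin{rmk}[Role of the weight]
On Kerr, \eqref{EqINl} is false for $\kappa=0$ and every bounded $\cC$. Indeed, a violation created at radius $R$ retains its charge with respect to $\pa_t$ for a time $\gtrsim R$, during which it occupies a volume $\cO(R^3)$.
\end{rmk}

\subsection{Elements of the proof}

We work with the formal adjoint of $\Box_g^\cC$, which we solve backwards in time. In this equation, the damping term feeds the deformation tensor $\delta_g^*K$ of the unknown $K$ back into a wave equation. The appearance of Killing fields as a cokernel is familiar from linearization stability \cite{Mon}. The difficulty here is that the feedback must be pointwise, and that it must work for all solutions at once.

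\textbf{Smoothing.} As discovered in \cite{HV}, strong damping turns the wave equation into a first order system at bounded frequencies. We view this system as the linearized equations of a fluid, whose velocity and sound speed are at our disposal. If its sound cone is timelike, which is Whitham's stability condition for wave hierarchies \cite[Chapter~10]{Whi}, there are energy estimates that are uniform in the damping strength. A strength proportional to $1/t$ (cf.\ \cite{Wir}) then gives propagators which, up to an arbitrarily small error, gain any fixed number of derivatives with a fixed bound. It thus suffices to make a propagator small in a very weak norm.

\textbf{Signals.} For Theorem~\ref{ThmIKill}, we use an oscillating damping term at a point $q$ to convert $\delta_g^*K(q)$ into a high frequency wave. This wave is invisible in weak norms. It is relayed along a broken null geodesic to any point $p\ll q$, where another oscillating term converts it back to low frequencies. In this way, pointwise feedback imitates nonlocal causal feedback, and the Hahn--Banach theorem finishes the proof. Related effects are the memory terms produced by homogenization \cite{Tar} and stabilization by oscillating output feedback \cite{MA}.

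\textbf{Transport.} For Theorem~\ref{ThmINl}, we use that the principal part of the fluid equations is independent of $g$. We let the fluid tear space into small cells, collect the content of each cell near its center, and carry these parcels towards the black holes. At the walls between cells, the flow has stagnation points. As at the saddle point in \cite[\S4.2]{HintzCD}, one must then combine expansion where the flow is subsonic with transport where it is supersonic. A Gaussian weight in the Mach number does this in a single inequality. Making the walls thin then overwhelms all terms that depend on $g$.

\textbf{Convergence.} For Theorem~\ref{ThmIExact}, we solve the undamped equation backwards from $t=\infty$. As in \cite{DHR}, sufficiently fast exponential decay beats the blue-shift. An auxiliary superluminal fluid confines the remaining error to the excised region.

\subsection{Outline}

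\begin{itemize}
\item In \S\ref{SD}, we introduce the dual equation.
\item In \S\ref{SA}, we prove the uniform energy estimates and the smoothing property.
\item Theorem~\ref{ThmIKill} is proved in \S\ref{SK}.
\item Theorems~\ref{ThmINl} and \ref{ThmIExact} are proved in \S\ref{SB} and \S\ref{SE}, which do not depend on \S\ref{SK}.
\end{itemize}

\section{The dual equation}
\label{SD}

We work on $I_t\times\Sigma$, where $I$ is a compact interval and $\dd t$ is timelike. Either $\Sigma$ is a closed manifold, or $\Sigma=\R^n$ and $g$ satisfies Definition~\ref{DefIConf}\eqref{ItIBound}. In the second case, all constants in \S\S\ref{SD}--\ref{SA} depend on $g$ only through $B$, provided $k$ is large in terms of $n$ and the Sobolev orders involved. This is because each estimate uses a fixed finite number of derivatives of the coefficients. We freely use the basic theory of linear and quasilinear hyperbolic systems \cite[Chapter~16]{Tay}.

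Put $\sfN^2=-1/g^{-1}(\dd t,\dd t)$, and let $\sfn$ be the normal of $\Sigma_t$ with $\sfn t=1$. We set
\[
  \omega[t]=(\omega,\nabla_\sfn\omega)|_{\Sigma_t}\in\cH^s=H^s\oplus H^{s-1}
\]
and write $\|\cdot\|_s$ for the norm of $\cH^s$. For open $O\subset\Sigma_t$, the norm of $\cH^s(O)$ is the infimum of the norms of all extensions. In \S\S\ref{SD}--\ref{SK}, we identify the slices and the fibers over them by the flow of $\sfn$ and parallel transport, so that $\nabla_\sfn=\pa_t$. This changes norms by bounded factors. Then
\[
  \sfN^2\Box_g^0=\pa_t^2+\Delta+\text{(first order terms)},
\]
where $\Delta$ is tangential, with scalar principal symbol $|\eta|^2:=\sfN^2g^{-1}(\eta,\eta)$ for $\eta(\sfn)=0$.

The operator $\Box_g^0$ is formally self-adjoint. Hence the formal adjoint of $\Box_g^\cC$ annihilates a 1-form $K$ if and only if $K$ solves the \emph{dual equation}
\begin{equation}
\label{EqD}
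  \sfN^2\Box_g^0K=\sfA\,\delta_g^*K,\qquad \sfA:=-2\sfN^2(\sfG_g\cC)^*\colon S^2T^*M\to T^*M.
\end{equation}
Since $\sfG_g$ is invertible for $n\geq2$, every bundle map $\sfA$ arises from exactly one $\cC$, namely
\begin{equation}
\label{EqDC}
  \cC=\tfrac12 g^{-1}(\dd t,\dd t)\,\sfG_g^{-1}\sfA^*.
\end{equation}
For $r\leq t$, we denote the backward propagator of \eqref{EqD} by $W_\sfA(r,t)\colon K[t]\mapsto K[r]$. Write
\[
  \delta_g^*K|_{\Sigma_t}=\sfD_tK[t],\qquad \sfD_t\colon\cH^s\to H^{s-1},\qquad \iota\beta:=(0,\beta).
\]
Then $\sfD_t\iota\beta=\dd t\otimes_s\beta$. The right-hand side of \eqref{EqD} adds the operator $\iota\sfA\sfD_t$, which is bounded on $\cH^s$, to the generator of the evolution.

By Duhamel's formula, $W_\sfA(r,t)$ is therefore defined also when $\sfA$ is only piecewise smooth in $t$. It is bounded in terms of the $L^1_tC^k_x$ norm of $\sfA$, and it is continuous from this norm to the operator norm on $\cH^s$. Consequently,
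\begin{equation}
\label{EqDSmooth}
  \parbox{0.85\textwidth}{multiplying $\sfA$ by a function of $t$, we can make it smooth and zero near both ends of the time interval, while changing the propagator arbitrarily little in norm.}
\end{equation}

\begin{lemma}[Duality]
\label{LemmaD}
Let $\omega$ and $K$ solve $\Box_g^\cC\omega=0$ and \eqref{EqD} in a relatively open subset of $[t_0,t_1]\times\Sigma$, in which one of them has compact support. If $\cC=0$ at $t=t_0,t_1$, then
\[
  \cQ(\omega[t],K[t]):=\int_{\Sigma_t}\sfN^{-1}\bigl(g^{-1}(\nabla_\sfn\omega,K)-g^{-1}(\omega,\nabla_\sfn K)\bigr)
\]
has the same value at $t=t_0$ and $t=t_1$. Moreover, $\|\omega[t]\|_{\cH^s(O)}$ is comparable to the supremum of $\cQ(\omega[t],\bK)$ over all $\bK\in\CIc(O)$ with $\|\bK\|_{1-s}\leq1$, uniformly in the open set $O$.
\end{lemma}
\begin{proof}
The 1-form $K^\nu\nabla_\mu\omega_\nu-\omega^\nu\nabla_\mu K_\nu+2(\sfG_g\cC\omega)_{\mu\nu}K^\nu$ is divergence-free. The second claim holds because $\cQ$ identifies $\cH^{1-s}$ with the dual of $\cH^s$, and the annihilator of $\CIc(O)$ consists of the data that vanish on $O$.
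\end{proof}

\section{General theory of acoustic damping}
\label{SA}

\begin{definition}[Acoustic maps]
Let $V$ be a vector field with $Vt=1$, and let $\sfc$ be a positive definite section of $S^2T\Sigma_t$. The associated \emph{acoustic map} $\sfP\colon S^2T^*M\to T^*M$ is given by
\[
  (\sfP\pi)(V)=\pi(V,V)+\sfc^{ij}\pi_{ij},\qquad (\sfP\pi)(X)=2\pi(V,X),\quad X\in T\Sigma_t.
\]
Its \emph{sound cone} consists of the vectors $V+X$, where $X\in T\Sigma_t$ and $\sfc^{-1}(X,X)\leq1$. We call $\sfP$ \emph{subcharacteristic} if these vectors are uniformly timelike for $g$. On $\R^n$, we require $V,\sfc,\sfc^{-1}$ to be bounded with all derivatives.
\end{definition}

The map $\sfP$ does not involve $g$. In the splitting $K\mapsto(K(V),K|_{T\Sigma_t})$, we have
\begin{equation}
\label{EqASymb}
  \sfP(\zeta\otimes_s\cdot)=\begin{pmatrix}\zeta(V)&\sfc(\zeta,\cdot)\\ \zeta|_{T\Sigma_t}&\zeta(V)\end{pmatrix}.
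\end{equation}
This is the identity for $\zeta=\dd t$. For every $\zeta$, it is symmetric for the fiber inner product $K(V)^2+\sfc(K,K)$, with eigenvalues $\zeta(V)$ and $\zeta(V)\pm\sfc(\zeta,\zeta)^{1/2}$; compare \cite[\S3]{HintzCD}. Thus $\sfP\delta_g^*K=0$ is a symmetric hyperbolic system whose solutions propagate inside the sound cone.

In this section, $\sfP$ is subcharacteristic on $[t_0,t_1]\times\Sigma$ and piecewise smooth in $t$. Constants may depend on the bounds for $\sfP$ and on the subdivision of the interval.

\subsection{Uniform bounds and the large parameter limit}

\begin{prop}[Uniform bounds]
\label{PropAUnif}
For every $N$ there exists $C$ such that $\|W_{\gamma\sfP}(r,t)\|_{\cH^s\to\cH^s}\leq C$ for $|s|\leq N$, $t_0\leq r\leq t\leq t_1$, and all piecewise smooth functions $\gamma=\gamma(t)\geq0$.
\end{prop}
\begin{proof}
It suffices to treat an interval on which $\sfP$ is smooth. Put
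\[
  z:=\sfP\delta_g^*K=\pa_tK+YK.
\]
The tangential operator $Y$ has principal symbol $i\mathsf y(\eta)$, where $\mathsf y(\eta)=\sfP(\eta\otimes_s\cdot)$ is symmetric. Each eigenvalue of $\mathsf y(\eta)$ is of the form $\eta(X)$ with $X$ in the sound cone. Therefore $|\mathsf y(\eta)|\leq\theta|\eta|$ for some $\theta<1$. For $\sfA=\gamma\sfP$, equation \eqref{EqD} becomes
\begin{equation}
\label{EqASys}
  \pa_tK=z-YK,\qquad \pa_tz=\gamma z+Yz-QK+R_1K+R_0z.
\end{equation}
Here $Q=\Delta+Y^2$, and $R_j$ has order $j$ and is independent of $\gamma$. The principal symbol $|\eta|^2-\mathsf y(\eta)^2$ of $Q$ is positive definite and commutes with $\mathsf y(\eta)$.

Let $\la\nabla\ra=(1+\nabla^*\nabla)^{1/2}$, defined using time-independent metrics and connection. Applying $\la\nabla\ra^{s-1}$ to $K$ and $z$ preserves the form of \eqref{EqASys} and the principal symbols, and it leaves the term $\gamma z$ unchanged. We may thus assume $s=1$, with $Y,Q,R_j$ now pseudodifferential.

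Let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2$ with the fiber inner product above. By G\aa rding's inequality, we can change $Q$ and $R_1$ by the same first order operator so that $Q=Q^*$ and $\la QK,K\ra\sim\|K\|_{H^1}^2$. Then
\[
  E:=\la QK,K\ra+\|z\|^2\sim\|K[t]\|_1^2.
\]
Since $Y+Y^*$ has order $0$ and $QY+Y^*Q$ has order $2$, we obtain
\begin{equation}
\label{EqAEnergy}
  \pa_tE\geq2\gamma\|z\|^2-CE
\end{equation}
with $C$ independent of $\gamma$. Now integrate backwards in time.
\end{proof}

\begin{prop}[Large parameter limit]
\label{PropALim}
Let $K$ solve \eqref{EqD} with $\sfA=h^{-1}\sfP$, $h\in(0,1)$. Let $K^0$ solve $\sfP\delta_g^*K^0=0$ with $K^0=K$ at $t=t_1$. Then $\|K[t_0]-K^0[t_0]\|_0\leq Ch\|K[t_1]\|_2$.
\end{prop}
\begin{proof}
Normalize $\|K[t_1]\|_2=1$. By Proposition~\ref{PropAUnif} and \eqref{EqASys}, both $z$ and $\pa_tz-h^{-1}z$ are uniformly bounded in $L^2$ on each interval $(t',t'')$ where $\sfP$ is smooth. Hence $\|z(t)\|\leq C(h+e^{-(t''-t)/h})$ there. Since $(\pa_t+Y)(K-K^0)=z$, the $L^2$ energy estimate gives $\|K-K^0\|\leq Ch$. The same equation then bounds $\pa_t(K-K^0)$ at $t=t_0$ by $Ch$ in $H^{-1}$.
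\end{proof}

\subsection{Smoothing}

\begin{prop}[Smoothing up to a small error]
\label{PropASm}
Let $\sfP$ be smooth, and let $N\in\N$. There exist $C$ and, for all small $\tau>0$, piecewise smooth functions $\gamma_\tau(t)\geq0$ such that $W_{\gamma_\tau\sfP}(t_0,t_1)=S_\tau+R_\tau$ with
\[
  \|S_\tau\|_{\cH^{-N}\to\cH^N}\leq C,\qquad \|R_\tau\|_{\cH^s\to\cH^s}\leq C\tau,\quad |s|\leq N.
\]
For $\Sigma=\R^n$, the functions $\gamma_\tau$ depend on $g$ and $\sfP$ only through their bounds.
\end{prop}
\begin{proof}
We may assume $t_0=0$.

\pfstep{Decay at high frequencies.} Let $\gamma=\mu/t$, where $\mu\geq\max(1,t_1)$, so that $\gamma\geq1$ and $|\gamma'|\leq\gamma^2$. We use the notation and the reduction to $s=1$ from the proof of Proposition~\ref{PropAUnif}. From \eqref{EqASys} and Cauchy--Schwarz, we get
\[
  \pa_t\la K,z\ra\leq-\tfrac12E+C_1\bigl(\|z\|^2+\gamma^2\|K\|^2\bigr),
\]
with $C_1\geq1$ independent of $\mu$. Put $\tilde E=E-C_1^{-1}\gamma\la K,z\ra$. Then $|\tilde E-E|\leq\frac12E+\frac12\gamma^2\|K\|^2$, and \eqref{EqAEnergy} gives
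\[
  \pa_t\tilde E\geq\Bigl(\frac{\gamma}{2C_1}-C\Bigr)E-2\gamma^3\|K\|^2.
\]
Fix $\mu$ so large that the expression in parentheses is at least $3/t$, for all $|s|\leq N$. Then $\pa_t(t^{-2}\tilde E)\geq-Ct^{-5}\|K\|^2$. We integrate this from $t$ to $t_1$, and bound $\|K\|$ using Proposition~\ref{PropAUnif} at regularity $s-1$. Undoing the reduction to $s=1$, we find
\begin{equation}
\label{EqALY}
  \|W_{\gamma\sfP}(t,t_1)\bK\|_s\leq C\bigl(t\|\bK\|_s+t^{-1}\|\bK\|_{s-1}\bigr).
\end{equation}

\pfstep{Gain of a quarter derivative.} Let $\gamma_\tau=\gamma1_{\{t>\tau\}}$ and $W=W_{\gamma_\tau\sfP}(0,t_1)$. By Proposition~\ref{PropAUnif}, the right-hand side of \eqref{EqALY} also bounds $\|W\bK\|_s$, for every $t\in[\tau,t_1]$. Let $\Pi_j$ be the spectral projector of $\la\nabla\ra$ for $[2^j,2^{j+1})$, and put $\Pi=\sum_{2^j\leq\tau^{-2}}\Pi_j$. For the indices in this sum, we take $t=\min(2^{-j/2},t_1)$ and obtain
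\[
  \|W\Pi_j\bK\|_s\leq C2^{-j/2}\|\Pi_j\bK\|_s\leq C2^{-j/4}\|\bK\|_{s-1/4}.
\]
Thus $W\Pi\colon\cH^{s-1/4}\to\cH^s$ is bounded uniformly in $\tau$. Taking $t=\tau$ gives $\|W(1-\Pi)\bK\|_s\leq C\tau\|\bK\|_s$.

\pfstep{Conclusion.} Divide $[t_0,t_1]$ into $8N$ subintervals and use this construction on each of them. Let $S_\tau$ be the product of the $8N$ operators $W\Pi$.
\end{proof}

\section{Constraint damping in the absence of Killing fields}
\label{SK}

Write $I^+_{t_1}(p)=I^+(p)\cap\{t<t_1\}$. This open set is connected, since any two of its points lie in the future of a common point of $I^+(p)$ close to $p$. The precise version of Theorem~\ref{ThmIKill} is:

\begin{thm}[Damping in a given time]
\label{ThmK}
Let $(M,g)$ and $t$ be as in Theorem~\ref{ThmIKill}. Let $t_0<t_1$, and let $F\subset\Sigma_{t_1}$ be compact. Assume that
\begin{equation}
\label{EqKHyp}
  \parbox{0.85\textwidth}{there is no $p\in\Sigma_{t_0}$ such that $I^+_{t_1}(p)$ is contained in $J^-(F)$ and carries a nontrivial Killing field.}
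\end{equation}
Then for all $\eps>0$ and $N\in\N$ there exists $\sfA\in\CIc(\{t_0<t<t_1\})$ such that $\|W_\sfA(t_0,t_1)\bK\|_s\leq\eps\|\bK\|_s$ for $|s|\leq N$ and all $\bK\in\cH^s$ supported in $F$.
\end{thm}

The flow of $\sfn$ gives $M=\R\times\Sigma$ and $g=-\sfN^2\dd t^2+g_t$. Hypothesis and conclusion only involve a neighborhood of the compact set $J^-(F)\cap\{t\geq t_0\}$. We may therefore replace $\Sigma$ by the double of a large compact domain, extend $\sfN$ and $g_t$, and cut off $\sfA$ at the end. Thus \emph{we assume in the proof that $\Sigma$ is closed}. All times below lie in $[t_0,t_1]$.

\subsection{Impulses}

Fix an integer $m>\frac n2+2$, and let $\cB$ be the Banach space of bounded operators $\cH^m\to\cH^{-m}$. By Rellich's theorem,
\begin{equation}
\label{EqKWeak}
  \parbox{0.85\textwidth}{a bounded sequence of operators on $\cH^1$ that converges in the weak operator topology also converges in $\cB$.}
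\end{equation}

Let $\beta$ and $\sigma$ be sections of $T^*M$ and $S^2TM$ over an open set $O\subset\Sigma_r$ such that
\begin{equation}
\label{EqKNil}
  \sigma(\dd t\otimes_s\beta)=0,
\end{equation}
and let $f\in\CIc(O)$. We call the operator
\[
  \bK\mapsto\bK+\iota\bigl(f\sigma(\sfD_r\bK)\beta\bigr)
\]
an \emph{impulse} at time $r$. A \emph{generalized propagator} on $[r,t]$ is a finite, time-ordered product of impulses and of propagators $W_\sfA$ whose time intervals subdivide $[r,t]$. It is bounded on every $\cH^s$.

Let $\cR(r,t)$ be the closure in $\cB$ of the set of generalized propagators on $[r,t]$. If $W'$ and $W''$ are generalized propagators on $[r',r]$ and $[t,t']$, then
\begin{equation}
\label{EqKComp}
  W'\,\cR(r,t)\,W''\subset\cR(r',t').
\end{equation}

\begin{lemma}[Impulses as limits]
\label{LemmaKImp}
For $r<t$, the operators $W_\sfA(r,t)$ with $\sfA\in\CIc((r,t)\times\Sigma)$ are dense in $\cR(r,t)$.
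\end{lemma}
\begin{proof}
Consider an impulse at time $r'$, and let $b(\pi)=f\sigma(\pi)\beta$. By \eqref{EqKNil}, we have $(\iota b\sfD_{r'})^2=0$, so the impulse equals $\exp(\iota b\sfD_{r'})$. Take $\sfA=-\tau^{-1}b$ on a time interval of length $\tau$ within distance $\cO(\tau)$ of $r'$. The propagator over this interval is bounded on each $\cH^s$, uniformly in $\tau$. By Duhamel's formula, it differs from the impulse by $\cO(\tau)$ as a map $\cH^{s+1}\to\cH^s$. Replace all impulses of a generalized propagator in this way, let $\tau\to0$, and use \eqref{EqDSmooth}.
\end{proof}

We are interested in the closed linear subspace
\[
  \cZ(r,t):=\{Z\in\cB\colon\cR(r,t)+\R Z\subset\cR(r,t)\}.
\]
By Lemma~\ref{LemmaKImp}, $Z\in\cZ(r,t)$ as soon as $W_\sfA(r,t)+\R Z\subset\cR(r,t)$ for all $\sfA\in\CIc((r,t)\times\Sigma)$.

\subsection{Signals along broken null geodesics}

For $q\in\Sigma_t$ and $\sigma\in S^2T_qM$, define the functional $\sfe_{q,\sigma}(\bK)=\sigma(\sfD_t\bK(q))$ on $\cH^m$. We write $\mathbf v\otimes\sfe$ for the operator $\bK\mapsto\sfe(\bK)\mathbf v$.

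\begin{prop}[Nonlocal feedback]
\label{PropKSignal}
Let $p\in\Sigma_r$ and $q\in I^+(p)\cap\Sigma_t$. Then $(\mathbf v\delta_p)\otimes\sfe_{q,\sigma}\in\cZ(r,t)$ for all $\sigma\in S^2T_qM$ and $\mathbf v\in T_p^*M\oplus T_p^*M$.
\end{prop}
\begin{proof}
Fix $\sfA\in\CIc((r,t)\times\Sigma)$.

\pfstep{The path.} Fix a finite atlas of $\Sigma$, and consider a function $\phi$, defined near a point of some slice, that is linear with unit gradient in a chart. It has two extensions $\phi_\pm$ solving the eikonal equation. By compactness, there exists $\tau_0>0$ such that these exist for time $\tau_0$ near the two null geodesics through the given point, and such that these geodesics do not meet again within time $\tau_0$.

We join $q$ to $p$ by a broken null geodesic with vertices $q=p_0,p_1,\ldots,p_l=p$, at times $t=r_0>\cdots>r_l=r$ with $r_j-r_{j+1}<\tau_0$. To find one, cut a timelike curve into short pieces with endpoints $p'\ll q'$. Follow a future null geodesic from $p'$ until it leaves $I^-(q')$. The exit point equals $q'$ or is joined to it by a null geodesic.

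\pfstep{The inductive claim.} Extend $\sigma$ near $q$ with constant coefficients in local coordinates $(t,x)$. We claim that for each $j$ there are a neighborhood $O_j\subset\Sigma_{r_j}$ of $p_j$, a diffeomorphism $\Phi_j$ from $O_j$ to a neighborhood of $q$ in $\Sigma_t$ with $\Phi_j(p_j)=q$, and a nowhere vanishing section $\beta_j$ of $T^*M$ over $O_j$, such that
\begin{equation}
\label{EqKInd}
  X_j(f)\colon\bK\mapsto W_\sfA(r_j,t)\bK+\iota\bigl(f\,\Phi_j^*(\sigma(\sfD_t\bK))\,\beta_j\bigr)
\end{equation}
lies in $\cR(r_j,t)$ for all $f\in\CIc(O_j)$. For $j\geq1$, the value $\beta_j(p_j)$ can be any covector with $g^{-1}(\beta_j,\beta_j)\neq0$.

For $j=0$, take $\Phi_0=\mathrm{Id}$ and a constant nonzero solution $\beta_0$ of the single linear equation \eqref{EqKNil}. Then $X_0(f)$ is an impulse.

\pfstep{Emission.} Assume the claim for $j$. Choose $\phi$ near $p_j$ as above, so that the ray of $\phi_+$ through $p_j$ is the segment leading to $p_{j+1}$. Shrink $O_j$ so that its images in $\Sigma_{r_{j+1}}$ under the two families of rays are disjoint. Let $\psi\in\CIc(O_j)$, and let $K_\lambda$ solve \eqref{EqD} with $K_\lambda[r_j]=\iota(\psi\cos(\lambda\phi)\beta_j)$.

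We use geometric optics \cite{Lax}. Insert $\lambda^{-1}a_\pm\sin(\lambda\phi_\pm)$ into \eqref{EqD}. The terms of order $\lambda$ vanish by the eikonal equation. Those of order $1$ vanish if $a_\pm$ solves a real, linear, homogeneous ODE along the rays of $\phi_\pm$. We solve these ODEs with initial values
\[
  a_+=-a_-=\frac{\psi\beta_j}{\sfn\phi_+-\sfn\phi_-}\quad\text{at}\ t=r_j.
\]
By the energy estimate, the Cauchy data of $K_\lambda-\lambda^{-1}\sum_\pm a_\pm\sin(\lambda\phi_\pm)$ are $\cO(\lambda^{-1})$ in $\cH^1$. Near $p_{j+1}$ in $\Sigma_{r_{j+1}}$, we therefore have
\begin{equation}
\label{EqKWKB}
  \delta_g^*K_\lambda=(\psi\circ\Xi)\cos(\lambda\phi_+)\,\dd\phi_+\otimes_s\tilde\beta+\cO_{L^2}(\lambda^{-1}).
\end{equation}
Here $\Xi$ is the diffeomorphism to $O_j$ given by the rays of $\phi_+$, and $\tilde\beta$ is nowhere zero and independent of $\psi$.

\pfstep{Reception.} Fix $\chi\in\CIc(O_j)$ equal to $1$ near $p_j$, and choose $\beta_{j+1}$ with $g^{-1}(\beta_{j+1},\beta_{j+1})\neq0$. The null covector $\dd\phi_+$ is parallel to neither $\dd t$ nor $\beta_{j+1}$. By unique factorization of quadratic forms, $\dd t\otimes_s\beta_{j+1}$ and $\dd\phi_+\otimes_s\tilde\beta$ are linearly independent. On a small neighborhood $O_{j+1}$ of $p_{j+1}$ where $\chi\circ\Xi=1$, we can thus find $\sigma'$ with
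\[
  \sigma'(\dd t\otimes_s\beta_{j+1})=0,\qquad \sigma'(\dd\phi_+\otimes_s\tilde\beta)=2.
\]
Given $f\in\CIc(O_{j+1})$, let $J_\lambda$ be the impulse defined by $\beta_{j+1}$, $\sigma'$, and $f\cos(\lambda\phi_+)$. By \eqref{EqKComp},
\[
  J_\lambda\,W_\sfA(r_{j+1},r_j)\,X_j(\chi\cos(\lambda\phi))\in\cR(r_{j+1},t).
\]
These operators are bounded on $\cH^1$ uniformly in $\lambda$, since the oscillating factors only act as multipliers on $L^2$.

Apply them to smooth $\bK$ and expand the product into four terms. The first is $W_\sfA(r_{j+1},t)\bK$. Two terms contain exactly one oscillating factor and tend to $0$ weakly, because $\phi$ and $\phi_+$ have no critical points on the slices. For the fourth, we use \eqref{EqKWKB} with $\psi=\chi\Phi_j^*(\sigma(\sfD_t\bK))$. It equals
\[
  \iota\bigl(2f\cos^2(\lambda\phi_+)(\psi\circ\Xi)\beta_{j+1}\bigr)+o(1)\rightharpoonup\iota\bigl(f(\psi\circ\Xi)\beta_{j+1}\bigr).
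\]
By \eqref{EqKWeak}, the claim holds for $j+1$, with $\Phi_{j+1}=\Phi_j\circ\Xi$.

\pfstep{Conclusion.} Let $j=l$ in \eqref{EqKInd}, and let $f$ tend to an arbitrary multiple of $\delta_p$. Since $H^{m-1}\subset C^1$, the operators converge in $\cB$. Hence $\iota(\beta\delta_p)\otimes\sfe_{q,\sigma}\in\cZ(r,t)$ for non-null $\beta$, and so for all $\beta$ by linearity.

It remains to reach the first component of the Cauchy data. Let $\beta\in\CIc(I^-(q)\cap\Sigma_r;T^*M)$. Integrating the previous result over $p$, we see that $\iota\beta\otimes\sfe_{q,\sigma}$ lies in $\cZ(r+\tau,t)$ for all small $\tau\geq0$. Since $\sfA$ vanishes near time $r$, it follows from \eqref{EqKComp} that
\[
  W_\sfA(r,t)+\tau^{-1}\bigl(\iota\beta-W_0(r,r+\tau)\iota\beta\bigr)\otimes\sfe_{q,\sigma}\in\cR(r,t).
\]
As $\tau\to0$, the difference quotient converges to $(\beta,\beta')$, where $\beta'$ is smooth and supported in $\supp\beta$. Subtracting $\iota\beta'\otimes\sfe_{q,\sigma}$ shows $(\beta,0)\otimes\sfe_{q,\sigma}\in\cZ(r,t)$. Now let $\beta$ concentrate at $p$.
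\end{proof}

\subsection{Combination; proofs of Theorems~\ref{ThmK} and \ref{ThmIKill}}

We use Killing transport \cite{Kos}: the 1-jet of a Killing field solves a linear ODE along every curve. In particular, a nontrivial Killing field on a connected open set has a nowhere vanishing 1-jet.

\begin{lemma}[Limits of cones]
\label{LemmaKLim}
Let $p_j\to p$ and $T_j\to T\in(t(p),\infty]$. Then each compact subset of $I^+_T(p)$ lies in $I^+_{T_j}(p_j)$ for large $j$. If all $I^+_{T_j}(p_j)$ carry nontrivial Killing fields, then so does $I^+_T(p)$.
\end{lemma}
\begin{proof}
The first claim holds because the relation $\ll$ is open. For the second, normalize the 1-jets of the Killing fields at one point of $I^+_T(p)$ to have unit length, and pass to a convergent subsequence. By Killing transport, the fields converge in $C^1$ locally on $I^+_T(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmK}]
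\pfstep{Smallness in the weak norm.} Let $\cH^m_F$ be the subspace of $\cH^m$ of data supported in $F$. For $\bK\in\cH_F^m$, let $K\in C^2$ be the solution of $\Box_g^0K=0$ with $K[t_1]=\bK$. It is supported in $J^-(F)$.

Let $p\in\Sigma_{t_0}$, and suppose that $\delta_g^*K=0$ on $I^+_{t_1}(p)$. If this cone lies in $J^-(F)$, then $K$ vanishes on it by \eqref{EqKHyp}. Otherwise, $K$ vanishes on an open subset of the cone, and hence again on all of it. By continuity, $K[t_0](p)=0$. By the Hahn--Banach theorem in the Hilbert space $\cH_F^m$, each component of the map $\bK\mapsto K[t_0](p)$ is thus a norm limit of finite sums of functionals
\[
  \bK\mapsto\sigma(\delta_g^*K(q))=\sfe_{q,\sigma}\bigl(W_0(t(q),t_1)\bK\bigr),\qquad q\in I^+_{t_1}(p).
\]

Next, $W_0(t_0,t_1)$ is a limit in $\cB$ of Riemann sums $\bK\mapsto\sum_i\mu_iK[t_0](p_i)\delta_{p_i}$, where $\mu_i>0$ and $p_i\in\Sigma_{t_0}$. Given $\eps'>0$, Proposition~\ref{PropKSignal} therefore provides times $t_0<r_1<\cdots<r_l<t_1$ and $Z_j\in\cZ(t_0,r_j)$ such that
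\[
  X:=W_0(t_0,t_1)+\sum_{j=1}^lZ_jW_0(r_j,t_1)
\]
has norm less than $\eps'$ as a map $\cH_F^m\to\cH^{-m}$.

Define $X_1=W_0(t_0,r_1)+Z_1$ and $X_{j+1}=X_jW_0(r_j,r_{j+1})+Z_{j+1}$. By \eqref{EqKComp} and induction, $X_j\in\cR(t_0,r_j)$. Hence $X=X_lW_0(r_l,t_1)\in\cR(t_0,t_1)$. Lemma~\ref{LemmaKImp} now gives a smooth $\sfA$ with
\begin{equation}
\label{EqKSmallWeak}
  \|W_\sfA(t_0,t_1)\|_{\cH_F^m\to\cH^{-m}}<\eps'.
\end{equation}

\pfstep{Smallness in the strong norms.} We may assume $N\geq m$. For $\vartheta>0$, let $F_\vartheta$ be the closed $\vartheta$-neighborhood of $J^-(F)\cap\Sigma_{t_1-\vartheta}$ in $\Sigma_{t_1-\vartheta}$. For small $\vartheta$, the hypothesis \eqref{EqKHyp} also holds for $(t_0+\vartheta,t_1-\vartheta,F_\vartheta)$. Indeed, otherwise Lemma~\ref{LemmaKLim} and the closedness of the causal relation would contradict \eqref{EqKHyp}. Fix such $\vartheta$, and a cutoff $\chi$, supported in $F_\vartheta$, that equals $1$ near $J^-(F)\cap\Sigma_{t_1-\vartheta}$.

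The acoustic map with $V=\sfn$ and $\sfc=\frac14\sfN^2g_t^{-1}$ is subcharacteristic. We use it in Proposition~\ref{PropASm} on $[t_0,t_0+\vartheta]$ and on $[t_1-\vartheta,t_1]$, obtaining propagators $S'_\tau+R'_\tau$ and $S''_\tau+R''_\tau$. In between, we use a propagator $W$ satisfying the analogue of \eqref{EqKSmallWeak}. On data supported in $F$, the total propagator equals
\[
  (S'_\tau+R'_\tau)W\chi(S''_\tau+R''_\tau).
\]
Its norm on $\cH^s$, $|s|\leq N$, is at most $C\eps'+C_W\tau$, where $C$ is independent of $W$ and $\tau$. Choose first $\eps'$ and $W$, then $\tau$, and finally apply \eqref{EqDSmooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmIKill}]
Assume \eqref{ItINoKill} and fix $t_0$. We claim that \eqref{EqKHyp} holds for $F=\overline{\Omega_{t_1}}$ when $t_1$ is large. Otherwise, there are $T_j\to\infty$ and $p_j\in\Sigma_{t_0}$ such that $I^+_{T_j}(p_j)\subset J^-(\overline\Omega)$ carries a nontrivial Killing field. Being open, these cones lie in $I^-(\overline\Omega)\subset\Omega$, and so $p_j\in\Omega_{t_0}$. A subsequence of $p_j$ converges, and Lemma~\ref{LemmaKLim} contradicts \eqref{ItINoKill}.

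Since $\Omega$ is a past set, $W_\sfA(t_0,t_1)$ maps $\CIc(\Omega_{t_1})$ to $\CIc(\Omega_{t_0})$. Thus \eqref{ItIDamp} follows from Theorem~\ref{ThmK}, with $N+1$ in place of $N$, and Lemma~\ref{LemmaD}.

Conversely, let $K\neq0$ be a Killing 1-form on $I^+(p)\subset\Omega$. It solves \eqref{EqD} for every $\sfA$. Pick $t_0>t(p)$ and data $\omega[t_0]\in\CIc(I^+(p)\cap\Sigma_{t_0})$ with $\cQ(\omega[t_0],K[t_0])=1$. Given $t_1>t_0$, choose $\chi\in\CIc(I^+(p)\cap\Sigma_{t_1})$ equal to $1$ on $J^+(\supp\omega[t_0])\cap\Sigma_{t_1}$. Lemma~\ref{LemmaD} gives $\cQ(\omega[t_1],\chi K[t_1])=1$ for every $\cC$. Hence $\|\omega[t_1]\|_{\cH^s(\Omega_{t_1})}$ has a positive lower bound independent of $\cC$, and \eqref{ItIDamp} fails.
\end{proof}

\section{Nonlinear constraint damping on black hole spacetimes}
\label{SB}

Fix a black hole configuration and $B$. Throughout, $g$ is an arbitrary $(k,B)$-admissible metric, with $k$ large. \emph{No choice made in this section depends on $g$.}

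Let $\hat\sfn$ be the normal of the slices for $\hat g$, with $\hat\sfn t=1$. We call a vector $X$ with $\dd t(X)=1$ \emph{$\delta$-causal} if it is within Euclidean distance $\delta$ of a $\hat g$-causal vector $X'$ with $\dd t(X')=1$. The $\delta$-causal vectors form a convex set, which depends on the base point in a Lipschitz fashion. We fix $\delta>0$ so small that $g(X,X)\leq-(2B)^{-1}$ for all $4\delta$-causal $X$. Then the acoustic map $\sfP_0$ with $V=\hat\sfn$ and $\sfc=\delta^2\sum\pa_{x^i}^2$ is subcharacteristic.

\subsection{Choice of the acoustic map}

\begin{prop}[Transport towards the black holes]
\label{PropB}
Let $L>0$. There exist $T,C_0>0$ and $\rho\in(0,1)$ with the following property. For all $\eps>0$ and $t_0\geq0$, there is a piecewise smooth subcharacteristic acoustic map $\sfP$ on $[t_0,t_0+T]\times\R^n$, with bounds independent of $t_0$, such that all solutions of $\sfP\delta_g^*K=0$ satisfy:
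\begin{enumerate}
\item\label{ItBBound} $\|K[t_0]\|_0\leq C_0\|K(t_0+T)\|_{L^2}$.
\item\label{ItBSmall} Let $b\in\R$. If $K(t_0+T)$ is supported in $\{w\geq b\}$ and within distance $\rho$ of $\Omega_{t_0+T}$, then
\[
  \|K[t_0]\|_{\cH^0(\{w<b+L\})}\leq\eps\|K(t_0+T)\|_{L^2}.
\]
\end{enumerate}
\end{prop}

It is essential that $C_0$ does not depend on $\eps$.

\begin{proof}[Proof of Proposition~\ref{PropB}]
All hypotheses are uniform in time, so we may take $t_0=0$. On $[0,1]$, we put $\sfP=\sfP_0$.

On $[1,2]$, we use coordinates $(t,y)$ with $\hat\sfn y=0$ and $y=x$ at $t=2$. Fix $\nu\in(0,1)$ so small that $\hat\sfn+X\cdot\pa_y$ is $\delta$-causal for all $|X|\leq(n+1)\nu$. The cells will be the cubes of side length $\nu$ centered at the points $j\in\nu\Z^n$. The number $T>4$ will be fixed in \eqref{EqBT}, independently of all later choices.

\pfstep{Routes.} For $j\in\nu\Z^n$, let $x_j^0(t)$, $2\leq t\leq T$, be a $\hat g$-causal curve starting at $(2,j)$. If $(2,j)\in\Omega$, we take it to satisfy \eqref{EqIInfall}. Fix $\rho_0\in(0,1)$ so small that the curves $x_j^0(t)+(t-T+1)X$, $t\in[T-1,T]$, are $\delta$-causal for all $|X|\leq3\rho_0$.

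If $(T-1,x_j^0(T-1))\notin\Omega$, none of these curves can enter the past set $\Omega$. Otherwise, $x_j^0$ lies in $\Omega$ up to time $T-1$. Thus, for each $j$,
\begin{equation}
\label{EqBAlt}
  \dist(x_j^0(T),\Omega_T)\geq3\rho_0\qquad\text{or}\qquad w(T,x_j^0(T))\leq w(2,j)+C-T/C_w,
\end{equation}
where $C$ is independent of $T$.

We claim that for small $\rho\in(0,\rho_0)$ there are smooth $2\delta$-causal curves $x_j$, with uniformly bounded derivatives, such that
\[
  x_j(2)=j,\qquad |x_j-x_j^0|<\rho_0,\qquad |x_i(t)-x_j(t)|\geq4\rho\quad(i\neq j).
\]
First mollify $x_j^0$ at a small fixed scale and correct the initial point by a translation. This gives $\delta$-causal curves within distance $\rho_0/2$ of $x_j^0$. For some $\tau_1>0$, they stay within distance $\nu/8$ of their initial points until time $2+\tau_1$.

Next, add $\vartheta(t)X_j$ to the $j$-th curve. Here $\vartheta$ increases smoothly from $\vartheta(2)=0$ to the value $1$ on $[2+\tau_1,T]$, and $X_j$ lies in a small fixed ball. The separation for $t\leq2+\tau_1$ is then automatic. We choose the $X_j$ one at a time. Only a bounded number of other curves can come close to the $j$-th one. Each of them excludes from the choice of $X_j$ the $4\rho$-neighborhood of a curve of bounded length. The excluded set thus has measure $\cO(\rho^{n-1})$. Since $n\geq2$, it does not cover the ball when $\rho$ is small. This proves the claim.

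\pfstep{Carrying the parcels.} Let $\chi\in\CIc(\{|x|<2\};[0,1])$ equal $1$ on $\{|x|\leq1\}$. On $[2,T]$, we set
\[
  V=\hat\sfn+\sum_j\chi\Bigl(\frac{x-x_j(t)}{\rho}\Bigr)\bigl(\pa_t+x_j'(t)\cdot\pa_x-\hat\sfn\bigr),\qquad \sfc=c^2\sum_i\pa_{x^i}^2,
\]
where $c=\min(\delta,\frac\nu4,\frac{\rho}{2T})$. We fix $\rho<\nu$ so small that $V$ is $3\delta$-causal. Then the sound cone is $4\delta$-causal.

The energy estimate gives $\|K(2)\|_{L^2}\leq C\|K(T)\|_{L^2}$. Moreover, a curve that starts in $B_j:=\{|x-j|\leq\rho/2\}$ with velocity in the sound cone stays within distance $\rho$ of $x_j$. Hence $K(2)|_{B_j}$ only depends on $K(T)$ in $\{|x-x_j(T)|\leq\rho\}$. Under the hypothesis of part~\eqref{ItBSmall}, \eqref{EqBAlt} therefore implies
\begin{equation}
\label{EqBVanish}
  K(2)|_{B_j}=0\quad\text{unless}\quad w(2,j)\geq b+T/C_w-C,
\end{equation}
again with $C$ independent of $T$.

\pfstep{Collecting the parcels.} Let $\Theta$ be smooth, odd, and nondecreasing, with $\Theta(y)=y$ for $|y|\leq\frac34$ and $\Theta(y)=1$ for $y\geq1$. Put $\rho'=\rho/(4\sqrt n)$. For $\ell\in(0,\frac\nu4)$, define a smooth $\nu$-periodic function by
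\[
  v(y)=\begin{cases}-\nu\,\Theta(y/\rho'),&|y|\leq\nu/4,\\ \nu\,\Theta\bigl((y-\nu/2)/\ell\bigr),&|y-\nu/2|\leq\nu/4.\end{cases}
\]
In the coordinates $(t,y)$ on $[1,2]\times\R^n$, we take $V=\pa_t+\sum v(y^i)\pa_{y^i}$ and $\sfc=c^2\sum\pa_{y^i}^2$. The sound cone is $\delta$-causal. From now on, constants are independent of the wall thickness $\ell$.

Put $H_i=v'(y^i)$ and $\xi_i=v(y^i)/c$, so that $H_i\geq-C$ and $|\xi_i|\leq C$. Further, put
\[
  u=c^{-1}K(V),\qquad K_i=K(\pa_{y^i}),\qquad \mathcal E=u^2+\sum_iK_i^2.
\]
The metric enters $\sfP\delta_g^*K=0$ only through its Christoffel symbols, which are bounded. The equation thus reads
\begin{align*}
  Vu+c\sum_i\pa_iK_i&=\sum_iH_i\xi_iK_i+\cO(\mathcal E^{1/2}),\\
  VK_i+c\,\pa_iu&=H_iK_i+\cO(\mathcal E^{1/2}).
\end{align*}
For a bounded Lipschitz function $\Psi$, consider the weight $\varpi=\exp(\frac12|\xi|^2-\Psi)$. We have $c\,\pa_i(\frac12|\xi|^2)=H_i\xi_i$ and $V(\frac12|\xi|^2)=\sum H_i\xi_i^2$. An integration by parts gives
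\begin{equation}
\label{EqBIdent}
  \frac{\dd}{\dd t}\int\varpi\mathcal E\,\dd y=\int\varpi\Bigl(\sum_iH_iq_i-(V\Psi)\mathcal E-2cu\sum_iK_i\pa_i\Psi+\cO(\mathcal E)\Bigr)\dd y,
\end{equation}
where
\[
  q_i=(1+\xi_i^2)\mathcal E+4\xi_iuK_i+2K_i^2.
\]
The point of the Gaussian factor is that $q_i\geq\frac12\mathcal E$ for \emph{all} values of $\xi_i$. Indeed,
\[
  \bigl(\tfrac12+\xi_i^2\bigr)\bigl(\tfrac52+\xi_i^2\bigr)-4\xi_i^2=\bigl(\xi_i^2-\tfrac12\bigr)^2+1>0.
\]
Since also $q_i\leq C\mathcal E$, we have $H_iq_i\geq\frac12(H_i)_+\mathcal E-C\mathcal E$.

Now let $R(t)$ be affine with $R(1)=\nu/2$ and $R(2)=\rho'$, and take
\[
  \Psi=\sum_i\psi(t,y^i),\qquad \psi(t,y)=\frac1{2\ell}\bigl(\dist(y,\nu\Z)-R(t)\bigr)_+.
\]
Since $v$ points towards the nearest point of $\nu\Z$, we have, almost everywhere on $\{\psi>0\}$,
\[
  \pa_t\psi+v\pa_y\psi+c|\pa_y\psi|\leq\frac1{2\ell}\Bigl(\frac34\nu-|v|\Bigr)\leq\frac12(v')_+.
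\]
For the last step, note that $v'=\nu/\ell$ wherever $|v|<\frac34\nu$ and $\dist(y,\nu\Z)\geq\rho'$. The right-hand side of \eqref{EqBIdent} is therefore at least $-C\int\varpi\mathcal E\,\dd y$.

We have $\Psi\geq0$, with $\Psi=0$ at $t=1$. At $t=2$, we have $\Psi\geq\rho'/(2\ell)$ outside $\bigcup B_j$. Gr\"onwall's inequality now gives
\begin{equation}
\label{EqBCollect}
  \|K(1)\|_{L^2}\leq C\bigl(\|K(2)\|_{L^2(\bigcup B_j)}+e^{-\rho'/(4\ell)}\|K(2)\|_{L^2}\bigr).
\end{equation}

\pfstep{Conclusion.} On $[0,1]$, the equation does not involve $\ell$, so $\|K[0]\|_0\leq C\|K(1)\|_{L^2}$. This proves part~\eqref{ItBBound}.

For part~\eqref{ItBSmall}, write $K=K'+K''$ on $[0,2]$, where $K'$ is the solution with $K'(2)=K(2)1_{\bigcup B_j}$. By \eqref{EqBVanish} and finite speed of propagation, $K'$ is supported in $\{w\geq b+T/C_w-C'\}$. The constant $C'$ depends only on the configuration and $B$. We may thus fix $T$ at the outset so that
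\begin{equation}
\label{EqBT}
  T/C_w-C'>L.
\end{equation}
Then $K'[0]$ vanishes on $\{w<b+L\}$. By \eqref{EqBCollect}, $\|K''[0]\|_0\leq Ce^{-\rho'/(4\ell)}\|K(T)\|_{L^2}$. It remains to choose $\ell$ small.
\end{proof}

\subsection{Combination; proof of Theorem~\ref{ThmINl}}

Let $c_*$ bound the coordinate speed of light for admissible metrics. Let $L_0$ bound the change of $w$ between points whose times differ by at most $1$ and whose positions differ by at most $n+c_*+1$. Apply Proposition~\ref{PropB} with $L=2L_0+1$, and put $T_1=T+2$. We construct $\sfA$ on $[0,T_1]$. The construction on each interval $[lT_1,(l+1)T_1]$, $l\in\N$, is the same and has the same bounds.

\pfstep{The damping term.} We use three small parameters $\eps,h,\tau$. On $[0,1]$ and $[T_1-1,T_1]$, let $\sfA=\gamma_\tau\sfP_0$ be given by Proposition~\ref{PropASm}, with $N+2$ in place of $N$. On $[1,T_1-1]$, let $\sfA=h^{-1}\sfP$, with $\sfP$ from Proposition~\ref{PropB}. Write $W_h$ for the propagator over this middle interval. The total propagator is
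\[
  W=(S'_\tau+R'_\tau)\,W_h\,(S''_\tau+R''_\tau).
\]
Let $W^0$ map $K[T_1-1]$ to $K^0[1]$, in the notation of Proposition~\ref{PropALim}. For $|s|\leq N+1$, Propositions~\ref{PropAUnif}, \ref{PropALim}, and \ref{PropB}\eqref{ItBBound} give
\[
  \|W_h\|_{\cH^s\to\cH^s}\leq C_\eps,\qquad \|W_h-W^0\|_{\cH^2\to\cH^0}\leq C_\eps h,\qquad \|W^0\|_{\cH^2\to\cH^0}\leq C_0.
\]
We choose $h$ and $\tau$ so that $C_\eps(h+\tau)\leq\eps\leq1$. Then $\|W\|_{\cH^s\to\cH^s}\leq C$, with $C$ independent of $\eps$.

\pfstep{Localized bounds.} Let $\tilde\chi_i=\tilde\chi_0(\cdot-i)$, where $\tilde\chi_0\in\CIc(\{|x|<n\})$ equals $1$ on $\supp\chi_0$. Let $\bK\in\CIc(\Omega_{T_1})$, and suppose that $i,j\in\Z^n$ satisfy $w(0,i)<w(T_1,j)+1$.

The data $(S''_\tau+R''_\tau)\chi_j\bK$ are supported in $\Omega_{T_1-1}\cap\{|x-j|<n+c_*\}$. Let $\chi''$ equal $1$ on this set and be supported in its $\rho$-neighborhood, with bounds depending only on $\rho$. Let $\chi'\in\CIc(\{|x-i|<n+c_*+1\})$ equal $1$ for $|x-i|\leq n+c_*$. By finite speed of propagation,
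\[
  \tilde\chi_iW\chi_j\bK=\tilde\chi_i(S'_\tau+R'_\tau)\,\chi'W_h\chi''\,(S''_\tau+R''_\tau)\chi_j\bK.
\]
For $b=w(T_1,j)-L_0$, we have $w\geq b$ on $\supp\chi''$ and $w<b+L$ on $\supp\chi'$. Proposition~\ref{PropB}\eqref{ItBSmall} thus gives $\|\chi'W^0\chi''\|_{\cH^2\to\cH^0}\leq C\eps$. Altogether, for $|s|\leq N+1$,
\begin{equation}
\label{EqBMatrix}
  \|\tilde\chi_iW\chi_j\bK\|_s\leq a_{ij}\|\bK\|_s,\qquad a_{ij}=\begin{cases}C_1\eps,&w(0,i)<w(T_1,j)+1,\\ C_1,&\text{otherwise},\end{cases}
\end{equation}
with $C_1$ independent of $\eps$. The left-hand side vanishes when $|i-j|>R_0:=2n+c_*T_1$.

By \eqref{EqDSmooth}, we can keep these bounds while making $\sfA$ smooth and zero near $t=0,T_1$. The map $\sfA$ is independent of $g$, so \eqref{EqDC} defines a damping term $\cC(t,x,g(t,x))$ of the required form.

\pfstep{Decay.} Let $\Box_g^\cC\Ups=0$ in $\Omega$. Since $\Omega$ is a past set, $W\chi_j\bK\in\CIc(\Omega_0)$. Lemma~\ref{LemmaD} gives
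\[
  \cQ(\chi_j\Ups[T_1],\bK)=\sum_i\cQ(\chi_i\Ups[0],\tilde\chi_iW\chi_j\bK).
\]
Using \eqref{EqBMatrix} at regularity $1-s$, we obtain, for $|s|\leq N$,
\[
  \|\chi_j\Ups[T_1]\|_{\cH^s(\Omega_{T_1})}\leq C\sum_{|i-j|\leq R_0}a_{ij}\|\chi_i\Ups[0]\|_{\cH^s(\Omega_0)}.
\]
In this sum, $|w(T_1,j)-w(0,i)|\leq C_2$. Schur's test therefore yields
\[
  \|\Ups[T_1]\|_{s,\kappa}\leq C_3\bigl(e^{-\kappa}+\eps e^{C_2\kappa}\bigr)\|\Ups[0]\|_{s,\kappa},
\]
where $C_2,C_3,T_1$ are independent of $\kappa$ and $\eps$. Choose first $\kappa$ and then $\eps$ so that the prefactor is at most $e^{-\alpha T_1}$.

We iterate this over all intervals $[lT_1,(l+1)T_1]$ contained in $[t',t]$. On the at most two remaining intervals, we use the standard local energy estimate in the past set $\Omega$. This proves \eqref{EqINl}.\hfill$\square$

\section{Convergence to exact solutions}
\label{SE}

\begin{proof}[Proof of Theorem~\ref{ThmIExact}]
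We work in $t\geq t_*$ and put $s=N-2>\frac n2+2$. Write $\Ein(g)=(\sfG_g(\Ric(g)-\Lambda g))^\sharp$. This contravariant tensor satisfies $\dv_g\Ein(g)=0$ for every metric.

\pfstep{Splitting the error.} By \eqref{EqIEin} and Theorem~\ref{ThmINl},
\[
  \|\Ein(g)(t)\|_{H^{s+1}(\Omega_\infty)}\leq C\eps_0e^{-\alpha t}.
\]
Apply Stein's extension operator \cite[Chapter~VI]{Ste}, which is bounded $H^j(\Omega_\infty)\to H^j(\R^n)$ for all $j\in\N_0$, to each component of $\Ein(g)(t)|_{\Omega_\infty}$. Call the result $F$. On $\Omega$, the Bianchi identity expresses $\pa_t\Ein(g)^{0\mu}$ in terms of $\Ein(g)$ and its spatial derivatives. Since the extension operator commutes with $\pa_t$, we get
\begin{equation}
\label{EqEErr}
  \|F(t)\|_{H^{s+1}}+\|\dv_gF(t)\|_{H^s}\leq C\eps_0e^{-\alpha t}.
\end{equation}
The tensor $\Phi:=\Ein(g)-F$ vanishes in $\Omega$, and $\dv_g\Phi=-\dv_gF$. We take $t_1\geq t_*$ so large that the right-hand side of \eqref{EqEErr} is at most $1$ for $t\geq t_1$. Then $\Phi$ is bounded in $C^s+H^s$ in terms of $B$ alone.

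\pfstep{An auxiliary system.} Let $v\in\CIc(\R^n;\R^n)$ equal twice the unit normal pointing into $\Omega_\infty$ along $\pa\Omega_\infty$. Let $\sfP$ be the acoustic map with $V=\pa_t+v\cdot\pa_x$ and $\sfc=\sum\pa_{x^i}^2$. It need not be subcharacteristic. Denote its transpose by $\sfP^\top\colon TM\to S^2TM$.

We seek a metric $g'$ and a vector field $X$ on $[t_1,\infty)\times\R^n$ solving
\begin{equation}
\label{EqESys}
\begin{split}
  \Ein(g')-\bigl(\sfG_{g'}\delta_{g'}^*\Ups_g(g')\bigr)^\sharp&=\Phi+\sfP^\top X,\\
  \dv_{g'}(\Phi+\sfP^\top X)&=0.
\end{split}
\end{equation}
The first equation is a quasilinear wave equation for $g'$, in which $X$ is not differentiated. By \eqref{EqASymb}, the second is a symmetric hyperbolic system for $X$. Its principal part is independent of $g'$, and it contains at most one derivative of $g'$. Thus \eqref{EqESys} is a quasilinear hyperbolic system for $(g'-g,\pa(g'-g),X)\in H^s$. At $(g',X)=(g,0)$, its errors are $F$ and $-\dv_gF$.

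Let $E(t)$ be the square root of the usual $H^s$ energy for this system. There are $\delta_1,\alpha_1>0$ such that
\[
  -\pa_tE\leq\alpha_1E+C'\eps_0e^{-\alpha t}\quad\text{as long as}\quad E\leq\delta_1.
\]
The damping term does not appear in \eqref{EqESys}. Hence $\delta_1$ and $\alpha_1$ depend only on $n,N,B,\Omega_\infty$, and not on $\alpha$.

Suppose that $\alpha\geq\alpha_1+1$, and increase $t_1$ so that $C'\eps_0e^{-\alpha t_1}<\delta_1$. For small $\eps_0$, we can keep $t_1=t_*$. Solve \eqref{EqESys} backwards from $t=T$, with vanishing data for $g'-g$ and $X$. By a continuity argument, the solution exists on $[t_1,T]$ and satisfies
\[
  E(t)\leq C'\eps_0\int_t^\infty e^{\alpha_1(t'-t)}e^{-\alpha t'}\,\dd t'\leq C'\eps_0e^{-\alpha t}.
\]

At $\pa\Omega_\infty$, every vector in the sound cone points strictly into $\Omega$. So this boundary is an outflow boundary for the backward evolution of $X$ in $\Omega$. Since the equation for $X$ is homogeneous in $\Omega$, we conclude that $X=0$ there.

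As $T\to\infty$, a subsequence converges weakly, and locally strongly in lower norms. The limit solves \eqref{EqESys} on $[t_1,\infty)\times\R^n$, obeys the same bound, and has $X=0$ in $\Omega$.

\pfstep{The gauge condition.} Taking the $g'$-divergence of the first equation in \eqref{EqESys} and using the second gives
\[
  \Box_{g'}^0\Ups_g(g')=0\quad\text{on}\ [t_1,\infty)\times\R^n.
\]
The bound on $E$, together with the equation for $\pa_t^2g'$, gives $\|\Ups_g(g')[T]\|_1=\cO(e^{-\alpha T})$. The backward energy estimate now yields $\|\Ups_g(g')[t]\|_1\leq Ce^{\alpha_2(T-t)-\alpha T}$ for all $T\geq t$, where $\alpha_2$ depends on the same quantities as $\alpha_1$.

Put $\alpha_0=1+\max(\alpha_1,\alpha_2)$. For $\alpha\geq\alpha_0$, letting $T\to\infty$ shows that $\Ups_g(g')=0$. Since $\Phi$ and $X$ vanish in $\Omega$, we obtain $\Ein(g')=0$, and thus $\Ric(g')=\Lambda g'$, in $\Omega\cap\{t\geq t_1\}$.
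\end{proof}

\end{document}
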